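\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage[colorlinks,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Vb}{\overline{\operatorname{Var}}}
\newcommand{\osc}{\partial^{\mathrm{osc}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}
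\numberwithin{equation}{section}

\title[Multiscale functional inequalities from mixing]{Multiscale functional inequalities from mixing:\\ Analytic functionals and homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Quantitative stochastic homogenization has been developed twice: for coefficient fields that satisfy a functional inequality, and for fields that satisfy a mixing condition. We show that, for functionals that depend analytically on the field, the second setting reduces to the simplest case of the first. If $A$ is stationary and $\beta$-mixing, the centered moments of any analytic functional $X(A)$ are dominated by an average of the same moments over complex-valued fields with i.i.d.\ cells, where cells of size $\ell$ are weighted by the algebraic mixing rate at distance $\ell$. This gives multiscale Poincar\'e inequalities under mixing alone, and Gaussian concentration under a finite range of dependence. The change of law is necessary, as we show by a counterexample. Solutions of linear elliptic equations are analytic in the coefficients at any contrast. We thereby obtain, for algebraically mixing coefficients, the corrector growth rates known under functional inequalities and, if the mixing rate is integrable, the pathwise structure of fluctuations and the Gaussian limit of solutions.
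\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

There are two established ways to quantify the ergodicity of a stationary random field $A$ on $\R^d$. One is a mixing condition. The other is a functional inequality, such as the multiscale Poincar\'e inequality of Duerinckx and Gloria~\cite{DG1,DG2},
\begin{equation}\label{MSG}
\Var[X(A)]\le\E\bigg[\int_0^\infty\!\int_{\R^d}\big(\tilde\partial_{A,B_{\ell+1}(x)}X(A)\big)^2dx\,(\ell+1)^{-d}\pi(\ell)\,d\ell\bigg].
\end{equation}
Here $\pi$ is an integrable weight, and $\tilde\partial_{A,S}X$ is either the essential oscillation of $X$ given $A|_{\R^d\setminus S}$ or the $L^1(S)$ norm of its functional derivative. Mixing is adapted to sums of local variables, whereas~\eqref{MSG} applies to any function whose sensitivity can be estimated. In stochastic homogenization this has led to two parallel theories, see \cite{NS,GO11,GNO-quant,DGO1} for functional inequalities and \cite{AS,AM,AKM,GO} for mixing. Armstrong and Kuusi~\cite{AK} cover examples of both kinds by a hypothesis on the concentration of sums, which is fed into a renormalization argument. Their approach does not provide a sensitivity calculus for mixing fields.

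By \cite[Proposition~1.4]{DG1}, the covariance form of~\eqref{MSG} with the oscillation implies $\alpha$-mixing, at a rate given by the tail of $\pi$. No converse was expected. In~\cite{DG2} it is anticipated that even a finite range of dependence does not imply a Poincar\'e inequality, and the full characterization of fluctuations is singled out as the part of homogenization theory that is missing under mixing conditions.

We confirm that a finite range of dependence does not imply~\eqref{MSG}. Our main result is that a converse nevertheless holds for \emph{analytic} functionals, with the expected weight, once the right-hand side is evaluated under auxiliary product laws. It transfers estimates from fields with i.i.d.\ cells to mixing fields, and we use it to establish the missing theory of fluctuations.

\medskip
{\bf Notation.}
\begin{itemize}
\item $Q:=[0,1)^d$, $Q_z:=z+Q$ for $z\in\Z^d$, and $B_r(x)$ is the ball of radius $r$ around $x$;
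\item \emph{stationary} refers to translations by $\Z^d$, which includes $\R^d$-stationary fields;
\item $\|\cdot\|_q$ is the norm of $L^q(\Omega)$, and $[h]_z:=\|h\|_{L^2(Q_z)}$;
\item $\E_\mu$ and $\Var_\mu$ are the mean and variance under a law $\mu$, and $\Var[X]:=\E|X-\E X|^2$ for complex $X$;
\item $\lesssim$ means $\le$ up to a constant $C$ that depends only on the data of the statement at hand, with further dependence shown by subscripts.
\end{itemize}

\subsection{Analytic functionals and checkerboards}

Let $V$ be a finite-dimensional complex normed space. For compact $K\subset V$, let $\M(K)$ be the space of measurable maps $b:\R^d\to K$ with the $L^1_{\rm loc}$ topology. A random field with values in $K$ is a random element of $\M(K)$. For open $O\subset V$, let $\M(O)$ be the union of the sets $\M(K)$ over compact $K\subset O$. It is open in $L^\infty(\R^d;V)$.

\begin{defin}
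A functional $X:\M(O)\to\mathbb C$ is \emph{analytic} if it is bounded and continuous on $\M(K)$ for every compact $K\subset O$, and holomorphic on the intersection of $\M(O)$ with every finite-dimensional subspace of $L^\infty(\R^d;V)$.
\end{defin}

The example to keep in mind is $O=\{b\in\mathbb C^{d\times d}:|b-\Id|<1\}$, with the operator norm, and $X(b)=\int g\cdot\nabla u$, where $-\nabla\cdot b\nabla u=\nabla\cdot f$ and $f,g\in L^2$. Its analyticity is classical (cf.~\cite{GP}) and follows from the Neumann series and the energy estimate. There is no restriction on the contrast: a real matrix with $|ae|\le|e|$ and $e\cdot ae\ge\lambda|e|^2$ satisfies $|\lambda a-\Id|\le\sqrt{1-\lambda^2}$.

\begin{defin}
A \emph{checkerboard} with mesh $\ell\in\{1,2,\dots\}$ and origin $y\in\Z^d$ is the law $\mu$ of a random field whose restrictions to the cells $y+\ell Q_z$, $z\in\Z^d$, are independent and, up to translation, identically distributed. The law inside a cell is arbitrary.
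\end{defin}

For $R,D\ge1$, let $\beta(R,D)$ be the supremum of the total variation distance between the law of $(A|_{S_1},A|_{S_2})$ and the product of its marginals, over Borel sets $S_1,S_2$ of diameter at most $D$ at distance at least $R$. Our mixing assumption is that, for some $C_0,\gamma>0$,
\begin{equation}\label{mix}
\beta(R,D)\le C_0\Big(1+\frac DR\Big)^{C_0}R^{-\gamma}\qquad\text{for all }R,D\ge1.
\end{equation}
With $\alpha$ in place of $\beta$, this is the conclusion of \cite[Proposition~1.4(iii)]{DG1} for the weight $\pi(\ell)=(\ell+1)^{-1-\gamma}$. The field has a \emph{finite range of dependence} if its restrictions to any two sets at distance at least some fixed $R$ are independent. In that case~\eqref{mix} holds for every $\gamma$.

\subsection{From mixing to functional inequalities}\label{sec:main}

The main result states that, on analytic functionals, a mixing field is dominated by a mixture of checkerboards.

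\begin{theor}\label{th:main}
Let $O\subset V$ be open and convex, and let $A$ be a stationary random field with values in a compact set $K\subset O$. There is a compact set $K'\subset O$, depending only on $K$ and $O$, such that the following holds.
\begin{enumerate}[(i)]
\item If $A$ satisfies~\eqref{mix}, there is a probability measure $\Pi$ on checkerboards with values in $K'$, whose mesh satisfies $\Pi[\ell\ge L]\le CL^{-\gamma}$, such that for all analytic $X$ and all integers $p\ge1$,
\begin{equation}\label{dom}
\E\big|X(A)-\E X(A)\big|^{2p}\le C^p\int\E_\mu\big|X-\E_\mu X\big|^{2p}\,d\Pi(\mu).
\end{equation}
\item If $A$ has a finite range of dependence, there is a probability measure $\Pi$ on such checkerboards, with $\Pi[\ell\ge L]\le Ce^{-\sqrt L/C}$, such that for all analytic $X$ and all $q\ge1$,
\begin{equation}\label{dom2}
\big\|X(A)-\E X(A)\big\|_q\le C\int\big\|X-\E_\mu X\big\|_{L^q(\mu)}\,d\Pi(\mu).
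\end{equation}
\end{enumerate}
In both cases $\Pi$ is invariant under integer translations, and $C$ depends only on $d,K,O$ and on $C_0,\gamma$ or the range of dependence.
\end{theor}

The measure $\Pi$ is explicit: it is a countable sum of families with at most two real parameters. Since checkerboards are product measures, functional inequalities follow. For $b\in\M(K')$, let $\osc_{b,S}X$ be the supremum of $|X(b')-X(b'')|$ over all $b',b''\in\M(K')$ that agree with $b$ outside $S$.

\begin{cor}\label{cor:FI}
Let $X$ be analytic.
\begin{enumerate}[(i)]
\item In case \emph{(i)} of Theorem~\ref{th:main}, for all integers $p\ge1$,
\[\E\big|X(A)-\E X(A)\big|^{2p}\le(Cp)^p\int\E_\mu\bigg[\Big(\ell^{-d}\int_{\R^d}\big(\osc_{b,B_{2d\ell}(x)}X\big)^2dx\Big)^p\bigg]d\Pi(\mu).\]
\item In case \emph{(ii)}, if $\sup_b\osc_{b,Q_z}X\le c_z$ for all $z\in\Z^d$, then for all $r\ge0$,
\[\mathbb P\big[|X(A)-\E X(A)|\ge r\big]\le2\exp\Big(-\frac{r^2}{C\sum_zc_z^2}\Big).\]
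\end{enumerate}
\end{cor}

For $p=1$, item~(i) has the form of~\eqref{MSG}, with a weight whose tail is the mixing rate. For $p>1$ it is the counterpart of \cite[Proposition~1.10(ii)]{DG1}. Item~(ii) is McDiarmid's inequality. For arbitrary $X$ and $d\ge2$, the versions of it that we know either need more structure than a finite range of dependence, such as a good finitary coding~\cite{CGT}, or lose a power of the volume~\cite{ZLWW}. The next statement shows that the auxiliary laws cannot be replaced by the law of $A$.

\begin{prop}\label{prop:counter}
For $d\ge2$ there is a stationary field with values in $[0,1]$ and a finite range of dependence for which~\eqref{MSG} fails, for both derivatives and for every integrable weight, even if $X$ is restricted to polynomials in finitely many of the averages $\int_{Q_z}A$.
\end{prop}

The idea behind Theorem~\ref{th:main} is the following. As in Bernstein's blocking method, erasing the field on a grid of corridors leaves nearly independent blocks. Ordinarily the erased part produces an error. For a polynomial of degree $n$ there is none: its value at $A$ is an exact signed combination of its values at erased versions of $A$, with block size and total mass polynomial in $n$. For an analytic functional, such losses are absorbed by the geometric decay of the Taylor coefficients. The algebraic ingredients are borrowed from the analysis of Boolean functions: the symmetrization of Minsky and Papert~\cite{MP}, its combination with Markov's polynomial inequality by Nisan and Szegedy~\cite{NiSz}, and interpolation at the squares as in \v Spalek's dual polynomial~\cite{Sp}. We do not know whether $\alpha$-mixing would be enough in~\eqref{mix}.

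\subsection{Application to stochastic homogenization}\label{sec:hom}

Let $d\ge2$, and let $a$ be a stationary ergodic field of real, not necessarily symmetric, matrices with $|ae|\le|e|$ and $e\cdot ae\ge\lambda|e|^2$. The corrector $\phi_i$ solves $-\nabla\cdot a(\nabla\phi_i+e_i)=0$, where $\nabla\phi_i$ is stationary and square integrable and $\E\int_Q\nabla\phi_i=0$. Let $\Psi$ be the matrix with columns $\Psi_i:=\nabla\phi_i+e_i$. The homogenized matrix and the homogenization commutator are
\[\bar a:=\E\int_Qa\Psi,\qquad\Xi:=(a-\bar a)\Psi.\]
Given $f,g\in C_c^\infty(\R^d)^d$, let $u_\e,\bar u,\bar v\in\dot H^1(\R^d)$ solve
\[-\nabla\cdot a(\tfrac\cdot\e)\nabla u_\e=\nabla\cdot f,\qquad-\nabla\cdot\bar a\nabla\bar u=\nabla\cdot f,\qquad-\nabla\cdot\bar a^t\nabla\bar v=\nabla\cdot g.\]
For a matrix field $G$ with $\|G\|_*:=\sup_x(1+|x|)^{d+1}(|G|+|\nabla G|)(x)<\infty$, set
\[I_\e:=\int_{\R^d}g\cdot\nabla u_\e,\qquad J_\e(G):=\int_{\R^d}G:\Xi(\tfrac\cdot\e).\]
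Finally, let $\Lambda(t):=\log(2+t)$ if $d=2$, let $\Lambda(t):=1$ if $d\ge3$, and let
\[\Lambda_\gamma(t):=\begin{cases}\Lambda(t),&\text{if }\gamma>2;\\ \Lambda(t)\log(2+t),&\text{if }\gamma=2;\\ (1+t)^{2-\gamma},&\text{if }\gamma<2.\end{cases}\]

\begin{theor}\label{th:hom}
Assume that $a$ satisfies~\eqref{mix}. Let $0<\e\le\frac12$ and $\|G\|_*\le1$.
\begin{enumerate}[(i)]
\item \emph{Growth of correctors.} For all $z\in\Z^d$ we have $\E\int_{Q_z}|\phi-\int_Q\phi|^2\lesssim\Lambda_\gamma(|z|)$.
\item \emph{Size of fluctuations.} We have $\Var[I_\e]+\Var[J_\e(G)]\lesssim\e^{\gamma\wedge d}$, with an extra factor $|\log\e|$ if $\gamma=d$.
\item \emph{Pathwise structure.} If $\gamma>d$, then
\[\e^{-d}\Var\big[I_\e-J_\e(\nabla\bar v\otimes\nabla\bar u)\big]\lesssim\e^2\Lambda_{\gamma-d}(\tfrac1\e).\]
\item \emph{Gaussian limit.} If $\gamma>d$, there is a constant nonnegative symmetric tensor $\mathcal Q$ such that $\e^{-d/2}(J_\e(G)-\E J_\e(G))$ converges in law, together with its variance, to a centered Gaussian variable of variance $\int G:\mathcal QG$. Hence the same holds for $\e^{-d/2}(I_\e-\E I_\e)$, with $G=\nabla\bar v\otimes\nabla\bar u$.
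\end{enumerate}
\end{theor}

The rates in~(i) and~(ii) are those derived in \cite{GNO-quant,DGO2} from multiscale logarithmic Sobolev inequalities, there with stronger stochastic integrability. Under general algebraic mixing, suboptimal rates were obtained in~\cite{AM}. The Gaussian limit of solutions and the pathwise structure were first proved for i.i.d.\ conductances, by Gu and Mourrat~\cite{GM} and by Duerinckx, Gloria and Otto~\cite{DGO1} respectively. The pathwise structure was extended under functional inequalities in \cite{DGO2,DO,JO}, and for $\gamma>d+2$ the rate in~(iii) is the rate of those works. For a finite range of dependence, the corrector bounds and the white noise limit of $\Xi$ are due to \cite{AKM,GO}. A semigroup proof of the pathwise structure in that case was announced in \cite{DGO1,DGO2}, but we are not aware that it has appeared. To our knowledge all four items are new under~\eqref{mix}.

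\section{From mixing to functional inequalities}

We prove the statements of Section~\ref{sec:main}, beginning with the algebraic identity on which they rest.

\subsection{Erasing corridors}

Fix integers $n,w\ge1$ and set $m:=(n+1)^2$. The \emph{colour} of $s\in\R$ is the residue of $\lfloor s/w\rfloor$ in $\{0,\dots,m-1\}$. Let $\mathcal T_w\cong[0,1]^{m^d}$ be the set of functions $\R^d\to[0,1]$ that depend only on the colours of the coordinates. For a $d$-tuple $\omega=(\omega_1,\dots,\omega_d)$ of \emph{nonempty} sets of colours, define the \emph{mask} $\chi_{w,\omega}\in\mathcal T_w$ as the indicator of
\[\{x\in\R^d:\text{ for each $i$, the colour of $x_i$ is not in $\omega_i$}\}.\]
This set is $mw$-periodic. It is a union of \emph{boxes}, that is, products of maximal intervals, at mutual distance at least $w$. Each box lies in a single cell of the grid with mesh $mw$ and origin $y_{w,\omega}:=(w\min\omega_i)_i$.

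\begin{lem}\label{lem:erase}
There are real numbers $c_\omega=c_\omega^n$, with $\sum_\omega|c_\omega|\le(2n+2)^d$, such that every polynomial $P$ of degree at most $n$ on $\mathcal T_w$ satisfies $P(1)=\sum_\omega c_\omega P(\chi_{w,\omega})$.
\end{lem}

\begin{proof}
Let $d=1$ first, and let $R(j)$ be the average of $P(\chi_{w,\omega})$ over the sets $\omega$ of cardinality $j$, with $R(0):=P(1)$. If $P$ is a monomial in $r$ distinct variables, then $R(j)=\prod_{i=0}^{r-1}\frac{m-j-i}{m-i}$. So $R$ is always a polynomial of degree at most $n$. With $N:=n+1$, Lagrange interpolation at $1,4,\dots,N^2$ gives
\[R(0)=\sum_{l=1}^N\lambda_lR(l^2),\qquad\lambda_l=\prod_{i\ne l}\frac{i^2}{i^2-l^2}=\frac{2(-1)^{l-1}(N!)^2}{(N-l)!\,(N+l)!}.\]
As $|\lambda_l|\le2$, the claim holds with $c_\omega=\lambda_l\binom m{l^2}^{-1}$ if $|\omega|=l^2$, and $c_\omega=0$ otherwise. For general $d$, the polynomial $P(t_1\otimes\dots\otimes t_d)$ has degree at most $n$ in each $t_i\in[0,1]^m$, and we take $c_\omega=\prod_ic_{\omega_i}$.
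\end{proof}

\subsection{Proof of Theorem~\ref{th:main}: Domination by checkerboards}

After translating and taking a convex hull, we may assume that $K$ is convex and contains $0$. The argument has five steps.

\step1 Expansion in polynomials.

Let $U\subset\mathbb C$ be a convex open neighbourhood of $[0,1]$, small enough that $K':=\overline UK$ is a compact subset of $O$. By the Riemann mapping theorem there are $\rho\in(0,1)$ and a conformal map $\psi_0$ from the unit disc onto $U$ with $\psi_0(0)=0$ and $\psi_0(\rho^2)=1$. The function $\psi(\zeta):=\psi_0(\rho\zeta)$ is holomorphic near the closed disc, and $\psi(\rho)=1$. For $b\in\M(K)$, expanding $\zeta\mapsto X(\psi(\zeta)b)$ gives
\begin{equation}\label{taylor}
X(b)=X(0)+\sum_{k\ge1}\rho^kX_k(b),\qquad X_k(b):=\fint_{|\zeta|=1}\zeta^{-k}X(\psi(\zeta)b).
\end{equation}
On a finite-dimensional subspace, write $X=\sum_jH_j$ near $0$, where $H_j$ is a homogeneous polynomial of degree $j$. Then $X(\psi(\zeta)b)=\sum_j\psi(\zeta)^jH_j(b)$ for small $\zeta$. Since $\psi(0)=0$, only the terms $j\le k$ contribute to $X_k$. Thus $X_k$ is a polynomial of degree at most $k$ on every finite-dimensional subspace.

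\step2 Finite range of dependence.

Let $w$ be an integer larger than the range. Apply Lemma~\ref{lem:erase} with $n=k$ to $t\mapsto X_k(tA)$, and write $\chi^k_{w,\omega}$ for the corresponding masks. By~\eqref{taylor}, for every realization,
\begin{equation}\label{pathwise}
X(A)=X(0)+\sum_{k\ge1}\rho^k\sum_\omega c_\omega^k\fint_{|\zeta|=1}\zeta^{-k}X\big(\psi(\zeta)\chi_{w,\omega}^kA\big).
\end{equation}
The law of $\psi(\zeta)\chi^k_{w,\omega}A$ is a checkerboard with mesh $w(k+1)^2$ and values in $K'$, and the $k$-th term has total mass at most $\rho^k(2k+2)^d$. Subtracting expectations and using the triangle inequality yields~\eqref{dom2}. Translation invariance is dealt with in Step~5.

\step3 Comparison of two checkerboards.

Call a functional $\Phi$ on laws on $\M(K)$ \emph{admissible of degree $n$} if
\[\Phi(\mu)=\iint P(b,b')\,d\mu(b)\,d\mu(b'),\]
where $P\ge0$ is bounded and continuous, depends only on the restriction of $(b,b')$ to a bounded set, and is a polynomial of degree at most $n$ on finite-dimensional real subspaces.

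Let $\mu^0,\mu^1$ be checkerboards on the same grid, with values in $K$, whose cell laws $\nu^0,\nu^1$ are at total variation distance $\theta$. Write $\nu^i=(1-\theta)\nu+\theta\tilde\nu^i$ with probability measures $\nu,\tilde\nu^0,\tilde\nu^1$. For $s\in[0,1]$, let $\mu^i_s$ be the checkerboard with cell law $(1-s)\nu+s\tilde\nu^i$. We claim that every admissible $\Phi$ of degree $n$ satisfies
\begin{equation}\label{compare}
|\Phi(\mu^1)-\Phi(\mu^0)|\le16n^4\theta\sum_{i=0,1}\int_0^1\Phi(\mu_s^i)\,ds.
\end{equation}

To see this, realize $\mu_s^i$ in each cell $z$ as $(1-\tau_z)b_z+\tau_z\tilde b_z$, where $b_z\sim\nu$, $\tilde b_z\sim\tilde\nu^i$ and $\tau_z\sim\mathrm{Bernoulli}(s)$ are independent. Do the same for a second copy. Given the $b_z,\tilde b_z$ of both copies, $P$ is a polynomial of degree at most $n$ in finitely many Bernoulli variables. Hence $R_i(s):=\Phi(\mu_s^i)$ is a polynomial of degree at most $n$, and it is nonnegative on $[0,1]$.

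Markov's inequality on $[0,1]$ gives $\max|R_i'|\le2n^2\max R_i$. In particular $R_i\ge\frac12\max R_i$ on an interval of length $1/(4n^2)$, so that $\max R_i\le8n^2\int_0^1R_i$. Therefore $|R_i(\theta)-R_i(0)|\le16n^4\theta\int_0^1R_i$. Since $R_i(\theta)=\Phi(\mu^i)$ and $R_0(0)=R_1(0)$, this proves~\eqref{compare}.

\step4 Telescoping over the width of the corridors.

Assume~\eqref{mix} and let $\mu_A$ be the law of $A$. We construct for each $n$ a measure $\Pi_n$ on checkerboards with values in $K$ such that, for all admissible $\Phi$ of degree $n$ and all $L\ge1$,
\begin{equation}\label{polydom}
\Phi(\mu_A)\le\int\Phi\,d\Pi_n,\qquad\Pi_n[\ell\ge L]\le C_1n^{C_1}L^{-\gamma}.
\end{equation}

Write $\chi\mu$ for the image of $\mu$ under $b\mapsto\chi b$. Lemma~\ref{lem:erase}, applied to $t\mapsto P(tb,tb')$, gives for every law $\mu$ and every $w$,
\begin{equation}\label{repro}
\Phi(\mu)=\sum_\omega c_\omega\Phi(\chi_{w,\omega}\mu).
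\end{equation}
If $\chi$ is a mask or a product of two masks, let $\mu[\chi]$ be the law of the field that vanishes where $\chi$ does and whose restrictions to the boxes of $\chi$ are independent, each with the same law as the restriction of $A$. For $w=1,2,4,\dots$ set
\[\Sigma_w:=\sum_\omega c_\omega\Phi(\mu[\chi_{w,\omega}]).\]
For large $w$, at most one box meets the bounded set on which $P$ depends. Then $\Phi(\mu[\chi_{w,\omega}])=\Phi(\chi_{w,\omega}\mu_A)$, and $\Sigma_w=\Phi(\mu_A)$ by~\eqref{repro}. Hence
\begin{equation}\label{tele}
\Phi(\mu_A)=\Sigma_1+\sum_w(\Sigma_{2w}-\Sigma_w).
\end{equation}

Now apply~\eqref{repro} with width $w$ to each term of $\Sigma_{2w}$, and with width $2w$ to each term of $\Sigma_w$. With $\chi=\chi_{w,\omega}$ and $\chi'=\chi_{2w,\omega'}$ this gives
\[\Sigma_{2w}-\Sigma_w=\sum_{\omega,\omega'}c_\omega c_{\omega'}\Big(\Phi\big(\chi\,\mu[\chi']\big)-\Phi\big(\chi'\mu[\chi]\big)\Big).\]
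We compare both laws in the bracket with $\mu[\chi\chi']$. The laws $\chi'\mu[\chi]$ and $\mu[\chi\chi']$ are checkerboards on the grid with mesh $2mw$ and origin $y_{w,\omega}$. A cell contains at most $(2m)^d$ boxes of $\chi\chi'$, at mutual distance at least $w$. We pass from the first cell law to the second by making these boxes independent one at a time inside each box of $\chi$. The total variation distance is thus at most
\[(2m)^d\beta\big(w,2\sqrt d\,mw\big)\le Cn^Cw^{-\gamma}.\]
The same holds for $\chi\,\mu[\chi']$ and $\mu[\chi\chi']$ on the grid with mesh $2mw$ and origin $y_{2w,\omega'}$.

By~\eqref{compare} and the bound on $\sum|c_\omega|$, we conclude that $|\Sigma_{2w}-\Sigma_w|$ is at most the integral of $\Phi$ against a measure of mass at most $Cn^Cw^{-\gamma}$ on checkerboards with mesh $2mw$. Moreover $\Sigma_1\le\sum_\omega|c_\omega|\Phi(\mu[\chi_{1,\omega}])$, and these checkerboards have mesh $m$. None of these measures depends on $\Phi$. By~\eqref{tele} their sum $\Pi_n$ satisfies~\eqref{polydom}.

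\step5 Conclusion.

Set $\Pi':=\sum_nn^{-C_1-2}\Pi_n$, so that $\Pi'[\ell\ge L]\lesssim L^{-\gamma}$. Suppose first that $X$ depends only on the restriction of the field to a bounded set. Then $P(b,b')=|X_k(b)-X_k(b')|^{2p}$ defines an admissible functional $\Phi_k$ of degree $2pk$. By~\eqref{taylor} and Jensen's inequality,
\[\Phi_k(\mu)\le4^p\fint_{|\zeta|=1}\E_{\psi(\zeta)\mu}\big|X-\E_{\psi(\zeta)\mu}X\big|^{2p}.\]
If $A'$ is an independent copy of $A$, Jensen's inequality and~\eqref{polydom} give
\begin{align*}
\E|X(A)-\E X(A)|^{2p}&\le\E|X(A)-X(A')|^{2p}\le(1-\rho)^{-2p}\sum_{k\ge1}\rho^k\Phi_k(\mu_A)\\
&\le(1-\rho)^{-2p}\sum_{k\ge1}\rho^k(2pk)^{C_1+2}\int\Phi_k\,d\Pi'.
\end{align*}
This proves~\eqref{dom}, where $\Pi$ is the normalized image of $\Pi'$ and of the uniform measure on the circle under $(\mu,\zeta)\mapsto\psi(\zeta)\mu$. For general $X$, apply~\eqref{dom} to $b\mapsto X(\mathbf 1_{B_R(0)}b)$ and let $R\uparrow\infty$ by dominated convergence.

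Finally, apply~\eqref{dom} or~\eqref{dom2} to $b\mapsto X(b(\cdot+x))$, average over $x\in\{1,\dots,N\}^d$, and let $N\uparrow\infty$. The left-hand side does not depend on $x$. On the right-hand side, each checkerboard is replaced in the limit by a uniformly chosen one of its $\ell^d$ translates. So $\Pi$ can be taken translation invariant.\qed

\subsection{Proof of Corollary~\ref{cor:FI}: Functional inequalities}

Let $X\in L^2(\Omega)$ be a function of countably many independent variables, and let $D_zX$ be its increment when the variable with index $z$ is resampled. The moment form of the Efron--Stein inequality \cite[Theorem~2]{BBLM} gives, for $q\ge2$,
\begin{equation}\label{ES}
\|X-\E X\|_q\le C\sqrt q\,\Big\|\Big(\sum_z|D_zX|^2\Big)^{1/2}\Big\|_q.
\end{equation}
We apply this to the cells of a checkerboard with mesh $\ell$. For every $x$ in the cell $z$ we have $|D_zX|\le\osc_{b,B_{2d\ell}(x)}X$, so~(i) follows from~\eqref{dom}. Under the assumption of~(ii), the Cauchy--Schwarz inequality gives $\sum|D_zX|^2\le\ell^d\sum c_z^2$. Since $\int\ell^{d/2}d\Pi\lesssim1$, we get from~\eqref{dom2} that $\|X(A)-\E X(A)\|_q^2\lesssim q\sum c_z^2$ for all $q\ge2$. This is equivalent to the stated tail bound.\qed

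\subsection{Proof of Proposition~\ref{prop:counter}: A counterexample}

For $L\ge2$, let $\Gamma_L\subset\Z^d$ be the boundary cycle of the square $\{0,\dots,L\}^2\times\{0\}^{d-2}$. Partition it into three arcs: the bottom side $S_1$, the rest $S_2$ of the left side, and the remainder $S_3$. Let $(\eta_v)_{v\in\Gamma_L}$ be uniform signs, conditioned on the three products $\prod_{v\in S_i}\eta_v$ being equal. For nonempty $S\subset\Gamma_L$, the expectation of $\eta_S:=\prod_{v\in S}\eta_v$ is $1$ if $S$ is the union of exactly two arcs, and $0$ otherwise. These unions are connected and intersect pairwise. So if $S,S'$ are nonempty, disjoint and not adjacent, then $\E[\eta_S\eta_{S'}]=0=\E[\eta_S]\E[\eta_{S'}]$. It follows that the restrictions of $\eta$ to disjoint nonadjacent sets are independent.

Take independent copies $\eta^{L,y}$ for all $L\ge2$ and $y\in\Z^d$. Encode the sequence of signs $(\eta_v^{L,z-v})_{L\ge2,\,v\in\Gamma_L}$ as a point of the middle-thirds Cantor set, and let $A$ take this value on $Q_z$. This field is stationary and has a finite range of dependence.

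Let $X$ be the common value of the three products for $\eta^{L,0}$, so that $\Var[X]=1$. Since $X$ can be read from any one of the arcs, its essential oscillation on $B_{\ell+1}(x)$ vanishes unless this ball meets all three sets $S_i+Q$. That requires $\ell+1\ge L/4$ and $|x|\lesssim\ell+1$. Hence~\eqref{MSG} would give $1\lesssim\int_{L/4-1}^\infty\pi$, which is false for large $L$.

Next, each digit is a locally constant function on the Cantor set. So $X$ is a smooth function of the averages $\int_{Q_v}A$, $v\in\Gamma_L$, whose gradient vanishes almost surely, and~\eqref{MSG} also fails for the functional derivative. Approximating this smooth function by polynomials in $C^1$, both sides of~\eqref{MSG} converge for either derivative, which proves the last assertion.\qed

\section{Application to stochastic homogenization}

We now prove Theorem~\ref{th:hom}. Theorem~\ref{th:main} reduces it to checkerboards, but these have complex values and arbitrary cell laws, and the constants must be uniform. We therefore give a complete proof for checkerboards. It adapts known arguments: the perturbative annealed estimate and the buckling of \cite{DO,JO}, the use of translation invariance to bound averaged solutions as in \cite{CGO}, and the formula for the derivative of the commutator from \cite{DGO1,GO}.

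\subsection{Preliminaries}

After multiplying $a$ by $\lambda$, all coefficient fields below are complex matrix fields with $|a-\Id|\le\kappa$, for a fixed $\kappa<1$. Their Hermitian part is at least $1-\kappa$, so the equations are strongly elliptic real systems. Dot products are bilinear, and a star marks the objects associated with the transposed field $a^t$.

For $T\in(0,\infty]$ and $h\in L^2(\R^d)^d$, let $\Hc_T(a)h:=\nabla\varphi$, where $\frac1T\varphi-\nabla\cdot a\nabla\varphi=\nabla\cdot h$. The transpose of $\Hc_T(a)$ is $\Hc_T(a^t)$, and $\Hc_T(a)$ converges strongly to $\Hc(a):=\Hc_\infty(a)$ as $T\uparrow\infty$. We use the following standard facts, which rely only on energy estimates and the ergodic theorem (see \cite{JKO,GNO-reg,GO}).

\begin{enumerate}[(F1)]
\item For $T<\infty$, the equation $\frac1T\phi_{T,i}-\nabla\cdot a(\nabla\phi_{T,i}+e_i)=0$ has a unique solution that is uniformly locally in $H^1$, and
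\[\sup_x\fint_{B_{\sqrt T}(x)}\big(T^{-1}|\phi_T|^2+|\nabla\phi_T|^2\big)\lesssim1.\]
Set $\Psi_{T,i}:=\nabla\phi_{T,i}+e_i$. The map $a\mapsto\Psi_T\in L^2_{\rm loc}$ is holomorphic, and it is continuous for the $L^1_{\rm loc}$ topology. If $a=a'$ outside a set $S$, then $[\Psi_T(a)-\Psi_T(a')]_z\le C_Te^{-\operatorname{dist}(z,S)/C_T}$.
\item For a stationary ergodic law, $\Psi_T\to\Psi=:\Psi_\infty$ in $L^2(\Omega\times Q)$. The homogenized matrix of $a^t$ is $\bar a^t$. There are skew-symmetric flux correctors $\sigma_i$ with
\[\nabla\cdot\sigma_i=a\Psi_i-\bar ae_i,\qquad-\Delta\sigma_{ijk}=\partial_j(a\Psi_i)_k-\partial_k(a\Psi_i)_j.\]
The field $\nabla\sigma$ is stationary, $\E\int_Q\nabla\sigma=0$, and $\E[\nabla\sigma]_0^2\lesssim1$. It is the limit in $L^2(\Omega\times Q)$ of the fields obtained by replacing $-\Delta$ by $\frac1T-\Delta$.
\item Let $\bar a_R(a)e$ be the average on $RQ$ of the flux of the $a$-harmonic function with boundary values $e\cdot x$. The entries of $\bar a_R$ are analytic functionals. The matrices $\bar a_R$ are bounded and elliptic uniformly in $R$ and $a$, and for a stationary ergodic law $\bar a_R\to\bar a$ almost surely.
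\end{enumerate}
Constant-coefficient theory also gives, uniformly over such matrices,
\begin{equation}\label{decay}
|\nabla\bar u|+|\nabla\bar v|+(1+|x|)\big(|\nabla^2\bar u|+|\nabla^2\bar v|\big)\lesssim(1+|x|)^{-d}.
\end{equation}
In particular $\|\nabla\bar v\otimes\nabla\bar u\|_*\lesssim1$. As an almost local substitute for $J_\e$ we use
\[J^T_\e(G):=\int_{\R^d}G:(a\Psi_T)(\tfrac\cdot\e).\]

\begin{prop}\label{prop:cb}
Let the law of $a$ be a checkerboard with mesh $1$ and $|a-\Id|\le\kappa$. For $0<\delta\le1$, $\|G\|_*\le1$, $z\in\Z^d$ and $0<T<\infty$,
\begin{gather}
\E\int_{Q_z}\Big|\phi-\int_Q\phi\Big|^2\lesssim\Lambda(|z|),\label{cb1}\\
\Var[I_\delta]+\Var[J_\delta(G)]\lesssim\delta^d,\qquad\Var[I_\delta-J_\delta(\nabla\bar v\otimes\nabla\bar u)]\lesssim\delta^{d+2}\Lambda(\tfrac1\delta),\label{cb2}\\
\delta^{-d}\Var[J_\delta(G)-J^T_\delta(G)]\lesssim\vartheta(T)+C_T\delta^2\Lambda(\tfrac1\delta),\label{cb3}
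\end{gather}
where $\vartheta(T)\lesssim1$, and $\vartheta(T)\to0$ as $T\uparrow\infty$. The function $\vartheta$ may depend on the law. The constants depend only on $d$, $\kappa$, the radius of the supports of $f,g$, and finitely many of their derivatives.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:cb}: Complex checkerboards}

A superscript $z$ indicates that the cell $Q_z$ has been resampled, and $D_zX:=X^z-X$. For a random field $h$ on the enlarged probability space, set $\tn h_s^2:=\int\|h(x)\|_s^2\,dx$. By Minkowski's inequality, $\sum_z\|[h]_z\|_s^2\le\tn h_s^2$ for $s\ge2$. We proceed in five steps.

\step1 A sensitivity inequality.

The operator $\Hc_T(\Id)$ is the Fourier multiplier $-k\otimes k/(T^{-1}+|k|^2)$. Its norm is at most $1$ for $\tn\cdot_2$. It is bounded for $\tn\cdot_4$, uniformly in $T$, by the Mikhlin theorem for $L^4(\Omega)$-valued functions \cite[Chapter~5]{HNVW}. By interpolation there is $r=r(d,\kappa)\in(2,2+\frac2d]$ such that its norm for $\tn\cdot_s$ is at most $2/(1+\kappa)$ whenever $2\le s\le r$. The Neumann series then gives
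\begin{equation}\label{meyers}
\tn{\Hc_T(a)h}_s+\tn{\Hc_T(a^t)h}_s\lesssim\tn h_s,\qquad2\le s\le r.
\end{equation}

Set $\nabla u:=\Hc(a)f(\delta\cdot)$ and $\nabla v:=\Hc(a^t)g(\delta\cdot)$, so that $I_\delta=\delta^d\int g(\delta\cdot)\cdot\nabla u$. Let $\Theta$ stand either for $\nabla u$, in which case $T=\infty$, or for $\Psi_{T,i}$. Subtracting the equations for $a$ and $a^z$ gives
\begin{equation}\label{Dz}
D_z\Theta=\Hc_T(a)\big((D_za)\Theta^z\big).
\end{equation}
For $\Theta=\Psi_i$ this identity is obtained by letting $T\uparrow\infty$. Let $M_q:=\sup_z\|[\Theta]_z\|_q$, and let $\frac1q+\frac1s=\frac12$ with $2<s\le r$. For any random field $h$, transposition gives $|\int h\cdot D_z\Theta|\le2[\Hc_T(a^t)h]_z[\Theta^z]_z$. As $\Theta^z$ has the law of $\Theta$, H\"older's inequality and~\eqref{meyers} yield
\begin{equation}\label{key}
\sum_z\E\Big|\int h\cdot D_z\Theta\Big|^2\lesssim M_q^2\,\tn h_s^2.
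\end{equation}
The norm on the right-hand side of~\eqref{ES} is the supremum of $(\sum_z\E|WD_zX|^2)^{1/2}$ over $\|W\|_s=1$. Applying~\eqref{key} to $Wh$, we get for deterministic compactly supported $h$,
\begin{equation}\label{weak}
\Big\|\int h\cdot(\Theta-\E\Theta)\Big\|_q\lesssim_qM_q\|h\|_{L^2}.
\end{equation}

\step2 Moment bounds: for all $q<\infty$, $T\in(0,\infty]$ and $z\in\Z^d$,
\begin{equation}\label{moments}
\|[\Psi_T]_z\|_q+\|[\nabla u]_z\|_q\lesssim_q1.
\end{equation}

We may take $q$ large and, by Fatou's lemma, $T<\infty$ in the first term. Then $M_q$ is finite, by (F1) or by the energy estimate. Write $\Theta=\nabla w$ with $-\nabla\cdot a\nabla w=\nabla\cdot f_1+f_0$, where $(f_1,f_0)$ is $(f(\delta\cdot),0)$ or $(0,-\phi_{T,i}/T)$. For large $R$ set
\[N:=\sup_x\Big\|\Big(\fint_{B_R(x)}|\Theta|^2\Big)^{1/2}\Big\|_q,\qquad F:=\|f_1\|_{L^\infty}+R\sup_z\|[f_0]_z\|_q.\]
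On a ball of radius $R$, split $w$ into an $a$-harmonic function and a function with zero boundary values. The hole-filling estimate for the first and the energy estimate for the second give, for some $\eta=\eta(d,\kappa)>0$,
\begin{equation}\label{hole}
M_q\lesssim R^{d/2-\eta}N+R^{d/2}F.
\end{equation}
For $0<\theta<1$, let $w_\theta(x):=\fint_{B_{\theta R}(x)}w$. We combine Caccioppoli's inequality, the bound $\|w-w_\theta\|_{L^2(B_{2R})}\le\theta R\|\Theta\|_{L^2(B_{3R})}$, and Poincar\'e's inequality for $w_\theta$, and find
\[N\lesssim\theta N+\sup_x\Big\|\fint_{B_{\theta R}(x)}\Theta\Big\|_q+F.\]
Fix $\theta$ so small that the first term is absorbed, and take $R\ge1/\theta$. By~\eqref{weak} we obtain $N\lesssim_qR^{-d/2}M_q+\sup_z[\E\Theta]_z+F$. Insert this into~\eqref{hole} and choose $R=R(d,\kappa,q)$ large enough to absorb the term $R^{-\eta}M_q$. The result is
\begin{equation}\label{buckle}
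M_q\lesssim_q\sup_z[\E\Theta]_z+\|f_1\|_{L^\infty}+\sup_z\|[f_0]_z\|_q.
\end{equation}

Let $\Theta=\Psi_{T,i}$. By (F1) and stationarity, $[\E\Theta]_z\lesssim1$. For $T\ge1$, Poincar\'e's inequality on dyadic balls with radii between $1$ and $\sqrt T$, together with (F1), gives $\|[\phi_{T,i}]_z\|_q\lesssim\sqrt T(1+M_q)$. So~\eqref{buckle} becomes $M_q\lesssim_q1+T^{-1/2}M_q$. This proves the claim for $T\ge T_0(d,\kappa,q)$, and for smaller $T$ it follows from (F1).

Let $\Theta=\nabla u$. It remains to bound $U_z:=(\E\nabla u)(z+\cdot)\in L^2(Q)$. The operator $\E\Hc(a)$ is bounded on $L^2$ and commutes with integer translations. So the differences of order $j\le d$ of the sequence $(U_z)$ have $\ell^2$ norm $\lesssim\delta^{j-d/2}$. Its Fourier series therefore satisfies $\int_{[-\pi,\pi]^d}(1+|k|/\delta)^{2d}\|\hat U(k)\|^2dk\lesssim\delta^{-d}$. By the Cauchy--Schwarz inequality, $\sup_z\|U_z\|\lesssim\int\|\hat U\|\lesssim1$. This proves~\eqref{moments}, which also holds for $\Psi_T^*$ and $\nabla v$.

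\step3 Growth of correctors: with the normalization $\int_Q(\phi,\sigma)=0$, for all $q<\infty$,
\begin{equation}\label{growth}
\big\|\,\|(\phi,\sigma)\|_{H^1(Q_z)}\big\|_q^2+\int_{Q_z}\|(\phi,\sigma)\|_r^2\lesssim_q\Lambda(|z|).
\end{equation}

By the approximation in (F2), $D_z\nabla\sigma_i$ is the image of the square integrable field
\begin{equation}\label{flux}
D_z(a\Psi_i)=(D_za)\Psi_i^z+aD_z\Psi_i
\end{equation}
under a bounded Fourier multiplier. So for deterministic compactly supported $h$ there is a deterministic $h'$, with $\|h'\|_{L^2}\lesssim\|h\|_{L^2}$, such that
\[D_z\int h\cdot\nabla\sigma_{ijk}=\int_{Q_z}h'\cdot(D_za)\Psi_i^z+\int a^th'\cdot D_z\Psi_i.\]
We treat the first term by~\eqref{moments} and the second by~\eqref{key}, as in the proof of~\eqref{weak}. Together with~\eqref{weak} this gives
\begin{equation}\label{weak2}
\Big\|\int h\cdot\big(\nabla(\phi,\sigma)-\E\nabla(\phi,\sigma)\big)\Big\|_q\lesssim_q\|h\|_{L^2}.
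\end{equation}

On $B_{2d}(0)$, the function $\sigma$ is harmonic up to a term whose gradient is bounded in $L^2$ by $C\|\Psi\|_{L^2(B_{2d}(0))}$. The mean value property thus yields
\[[\nabla\sigma]_0^2\lesssim\int_{B_{2d}(0)}|\Psi|^2+\int_Q\Big|\fint_{B_1(x)}\nabla\sigma\Big|^2dx,\]
so that $\|[\nabla\sigma]_0\|_q\lesssim_q1$ by~\eqref{moments} and~\eqref{weak2}.

Solving a Neumann problem on a ball of radius $C(1+|z|)$ gives a compactly supported $h$ with $-\nabla\cdot h=\mathbf 1_{Q_z}-\mathbf 1_Q$ and $\|h\|_{L^2}^2\lesssim\Lambda(|z|)$. Then $\int h\cdot\nabla(\phi,\sigma)=\int_{Q_z}(\phi,\sigma)$. This variable is centered, because $\E\nabla(\phi,\sigma)$ is a periodic gradient with zero mean. Now~\eqref{weak2} and Poincar\'e's inequality bound the first term in~\eqref{growth}. The second is bounded by Jensen's inequality and the embedding $H^1(Q_z)\subset L^r(Q_z)$. In particular~\eqref{cb1} holds.

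\step4 The increments of $I_\delta$ and $J_\delta$ have the same leading term.

Define the matrices
\[\xi^T_{ji}(z):=\int_{Q_z}\Psi^*_{T,j}\cdot(D_za)\Psi^z_{T,i},\qquad\xi:=\xi^\infty.\]
Their moments are bounded by~\eqref{moments}. We claim that
\begin{equation}\label{lead}
\sum_z\E\big|\delta^{-d}D_zJ_\delta(G)-G(\delta z):\xi(z)\big|^2\lesssim\delta^{2-d}\Lambda(\tfrac1\delta),
\end{equation}
and that the same holds with $I_\delta$ in place of $J_\delta(G)$ when $G=\nabla\bar v\otimes\nabla\bar u$. All error terms will be controlled by
\begin{equation}\label{sum}
\sum_z\delta^2(1+\delta|z|)^{-2d-2}\Lambda(|z|)\lesssim\delta^{2-d}\Lambda(\tfrac1\delta).
\end{equation}

Fix $i,j$ and set $\varphi:=G_{ji}(\delta\cdot)$. By~\eqref{growth}, $\varphi\phi_j^*$ and $\varphi\sigma_j^*$ belong to $H^1(\R^d)$ almost surely. The field~\eqref{flux} is divergence free, and testing it with $\varphi\phi_j^*$ gives
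\[\int\varphi e_j\cdot D_z(a\Psi_i)=\int(\varphi\Psi_j^*+\phi_j^*\nabla\varphi)\cdot\big((D_za)\Psi_i^z+aD_z\Psi_i\big).\]
Moreover $\varphi(a^t\Psi_j^*-\bar a^te_j)=\nabla\cdot(\varphi\sigma_j^*)-\sigma_j^*\nabla\varphi$, and $\nabla\cdot(\varphi\sigma_j^*)$ is orthogonal to gradients by skew-symmetry. Therefore
\[D_z\int\varphi\,\Xi_{ji}=\int_{Q_z}(\varphi\Psi_j^*+\phi_j^*\nabla\varphi)\cdot(D_za)\Psi_i^z+\int(\phi_j^*a^t-\sigma_j^*)\nabla\varphi\cdot D_z\Psi_i.\]
By~\eqref{moments} and~\eqref{growth}, the first integral differs from $\varphi(z)\xi_{ji}(z)$ by a variable with second moment $\lesssim\Lambda(|z|)\sup_{Q_z}|\nabla\varphi|^2$. By~\eqref{key}, the second moments of the last integral sum to at most $C\tn{(\phi_j^*a^t-\sigma_j^*)\nabla\varphi}_r^2$. In view of~\eqref{growth} and~\eqref{sum}, this proves~\eqref{lead}.

For $I_\delta$, set $\bar U:=(\nabla\bar u)(\delta\cdot)$ and $\bar V:=(\nabla\bar v)(\delta\cdot)$. The equations for $\phi$ and $\sigma$ give the usual identity for the error of the two-scale expansion,
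\[E_u:=\nabla u-\Psi\bar U=\sum_i\Big(\phi_i\nabla\bar U_i+\Hc(a)\big((\phi_ia-\sigma_i)\nabla\bar U_i\big)\Big),\]
and likewise for $E_v:=\nabla v-\Psi^*\bar V$. By~\eqref{decay}, \eqref{meyers}, \eqref{growth} and~\eqref{sum}, we have $\tn{E_u}_r^2+\tn{E_v}_r^2\lesssim\delta^{2-d}\Lambda(\frac1\delta)$. By~\eqref{Dz} and transposition,
\begin{align*}
\delta^{-d}D_zI_\delta&=\int_{Q_z}\nabla v\cdot(D_za)\nabla u^z\\
&=\int_{Q_z}\Psi^*\bar V\cdot(D_za)\Psi^z\bar U+\int_{Q_z}E_v\cdot(D_za)\nabla u^z+\int_{Q_z}\Psi^*\bar V\cdot(D_za)E_u^z.
\end{align*}
As before, the first term equals $(\nabla\bar v\otimes\nabla\bar u)(\delta z):\xi(z)$ up to an error controlled by~\eqref{sum}. By H\"older's inequality and~\eqref{moments}, the second moments of the other two terms sum to at most $C(\tn{E_v}_r^2+\tn{E_u}_r^2)$. The claim follows.

\step5 Conclusion.

The estimates~\eqref{cb2} follow from Step~4 and from~\eqref{ES} with $q=2$. For~\eqref{cb3}, note that $D_z\phi_T$ and $D_z(a\Psi_T)$ decay exponentially away from $Q_z$, by (F1). We may therefore test the equations for $D_z\phi_{T,i}$ and $\phi^*_{T,j}$ against each other, which gives $\int D_z(a\Psi_T)=\xi^T(z)$. Since $|G(\delta x)-G(\delta z)|\lesssim\delta(1+|x-z|)^{d+2}(1+\delta|z|)^{-d-1}$, it follows that
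\[\big|\delta^{-d}D_zJ_\delta^T(G)-G(\delta z):\xi^T(z)\big|\le C_T\,\delta\,(1+\delta|z|)^{-d-1}.\]
Combined with~\eqref{lead} and~\eqref{ES}, this gives~\eqref{cb3} with $\vartheta(T):=\E|\xi(0)-\xi^T(0)|^2$. By~\eqref{moments} and (F2), this quantity is bounded and tends to $0$.\qed

\subsection{Proof of Theorem~\ref{th:hom}: Mixing coefficient fields}

Let $\Pi$ be given by Theorem~\ref{th:main}(i) for $O=\{|b-\Id|<1\}$. For a checkerboard $\mu$ with mesh $\ell$, let $\overline\E_\mu$ and $\Vb_\mu$ denote the averages of the expectation and of the variance over its $\ell^d$ integer translates. The proof consists of four steps.

\step1 Transference.

Let $X$ be a linear combination of $I_\e$, $J_\e(G)$, $J_\e(\nabla\bar v\otimes\nabla\bar u)$, $J_\e^T(G)$ and $\int h\cdot\nabla\phi_i$, where $h\in L^2$ has compact support. We claim that
\begin{equation}\label{transfer}
\Var[X]\lesssim\int\Vb_\mu[X]\,d\Pi(\mu),
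\end{equation}
where on the right-hand side $\phi,\bar a,\bar u,\bar v$ are those of the law $\mu$.

Define $X_R$ by replacing $\Psi$ by $\Psi_R$ and $\bar a$ by $\bar a_R(a)$, also in the equations for $\bar u$ and $\bar v$. By (F1), (F3) and~\eqref{decay}, $X_R$ is an analytic functional. Since $\Pi$ is translation invariant, \eqref{transfer} holds for $X_R$. By (F2) and (F3), $X_R\to X$ in $L^2$, both under the law of $a$ and under each checkerboard. Finally, (F1) and stationarity give
\begin{equation}\label{energy}
\overline\E_\mu[\Psi_R]_z^2\lesssim1\qquad\text{for all }\mu,\ z\in\Z^d,\ R\in(0,\infty].
\end{equation}
So $\overline\E_\mu|X_R|^2$ is bounded uniformly in $\mu$ and $R$, and~\eqref{transfer} follows by dominated convergence.

\step2 Proof of (i), (ii) and (iii).

The variable $X=\int_{Q_z}\phi_i-\int_Q\phi_i$ is of the form $\int h\cdot\nabla\phi_i$, and it is centered under the law of $a$. For a checkerboard with mesh $\ell$,
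\[\overline\E_\mu|X|^2\le\fint_{\ell Q}\E_\mu|\phi(x+z)-\phi(x)|^2dx\lesssim(\ell\wedge|z|)^2\Lambda(|z|/\ell).\]
Here we used~\eqref{cb1}, rescaled by $\ell$, if $\ell\le|z|$, and~\eqref{energy} otherwise.

If $\e\ell\le1$, we rescale by $\ell$ and apply~\eqref{cb2} with $\delta=\e\ell$. Moving the origin of the grid only translates $f,g,G$ by at most $\sqrt d$, which does not affect the constants. If $\e\ell>1$, then~\eqref{energy} and the energy estimate for $u_\e$ bound the second moments of $I_\e$ and $J_\e$ by a constant. In both cases,
\begin{equation}\label{scaled}
\begin{gathered}
\Vb_\mu[I_\e]+\Vb_\mu[J_\e(G)]\lesssim(\e\ell\wedge1)^d,\\
\Vb_\mu[I_\e-J_\e(\nabla\bar v\otimes\nabla\bar u)]\lesssim(\e\ell\wedge1)^{d+2}\Lambda(\tfrac1{\e\ell}).
\end{gathered}
\end{equation}
We insert these bounds into~\eqref{transfer} and sum over dyadic ranges, using $\Pi[2^j\le\ell<2^{j+1}]\lesssim2^{-j\gamma}$. This gives (ii) and (iii), and also (i) after Poincar\'e's inequality on $Q_z$.

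\step3 Reduction of (iv) to $J_\e^T$.

From now on $\gamma>d$, so that $\int\ell^d\,d\Pi<\infty$. For a checkerboard with mesh $\ell$, (F1) bounds the covariance of $\int_{Q_z}h:a\Psi_T$ and $\int_{Q_{z'}}h:a\Psi_T$ by $C_T[h]_z[h]_{z'}e^{-(|z-z'|-C\ell)_+/C_T}$. By summation, and then by~\eqref{dom},
\begin{equation}\label{varT}
\Var_\mu\Big[\int h:a\Psi_T\Big]\lesssim_T\ell^d\|h\|^2_{L^2},\qquad\Var\Big[\int h:a\Psi_T\Big]\lesssim_T\|h\|_{L^2}^2.
\end{equation}
By~\eqref{scaled} and~\eqref{varT}, the quantity $\e^{-d}\Vb_\mu[J_\e(G)-J_\e^T(G)]$ is at most $C_T\ell^d$. By~\eqref{cb3}, its upper limit as $\e\downarrow0$ is at most $C\ell^d\vartheta_\mu(T/\ell^2)$, where $\vartheta_\mu$ belongs to the rescaled checkerboard. The latter expression is at most $C\ell^d$ and tends to $0$ as $T\uparrow\infty$. Applying Fatou's lemma and then dominated convergence in~\eqref{transfer}, we find
\begin{equation}\label{approx}
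\lim_{T\uparrow\infty}\limsup_{\e\downarrow0}\e^{-d}\Var[J_\e(G)-J^T_\e(G)]=0.
\end{equation}

\step4 Central limit theorem.

Fix $T$. We use a block renormalization in the spirit of~\cite{Newman}. For dyadic $L$, let
\[Z_L:=L^{-d/2}\int_{LQ}\big(a\Psi_T-\E[a\Psi_T]\big).\]
We claim that there is $\eta>0$ such that, for each integer $M$, the vector of the translates of $Z_L$ to the $M^d$ subcubes of $MLQ$ lies within Wasserstein distance $W_2\le C_{M,T}L^{-\eta}$ of a vector of independent copies of $Z_L$.

Let $w:=L^{1-\alpha}$ with $\alpha>0$ small. We make three modifications. First, remove from each integral the points within distance $w$ of the boundary of its subcube. By~\eqref{varT} the error in $L^2(\Omega)$ is $O(L^{-\alpha/2})$. Second, compute each integral with $a$ replaced by $\Id$ outside the set of points of the subcube at distance at least $w/2$ from its boundary. By (F1) the error is smaller than any power of $L$. Third, the $M^d$ variables now depend on sets at mutual distance at least $w$. By~\eqref{mix} they can be coupled with independent ones outside an event of probability $O(L^{\alpha C_0-(1-\alpha)\gamma})$. As they are $O(L^{d/2})$, the squared error is $O(L^{d-\gamma+\alpha(C_0+\gamma)})$, which is a negative power of $L$ for small $\alpha$. Undoing the first two modifications on the independent copies proves the claim.

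Let $\mathcal S$ map a centered law to the law of the sum of $2^d$ independent copies divided by $2^{d/2}$. This map does not increase $W_2$. The claim for $M=2$ gives $W_2(Z_{2L},\mathcal SZ_L)\lesssim_TL^{-\eta}$, and so $W_2(Z_{2^iL},\mathcal S^iZ_L)\lesssim_TL^{-\eta}$ for all $i$. By the classical central limit theorem, $\mathcal S^iZ_L$ converges in $W_2$ to a centered Gaussian law as $i\uparrow\infty$. Hence $(Z_L)$ is a Cauchy sequence for $W_2$, and its limit is centered Gaussian. Call its covariance $\mathcal Q_T$.

Given $\tau>0$, choose a dyadic $L$ with $\e L\in(\tau/2,\tau]$. Replace $G$ by a function that is constant on the cubes $\e LQ_z$ that meet $B_{1/\tau}(0)$ and vanishes elsewhere, and that tends to $G$ in $L^2$ as $\tau\downarrow0$. The error in $\e^{-d/2}J_\e^T(G)$ is controlled by~\eqref{varT}, and the claim applies to the boundedly many cubes that remain. Letting $\e\downarrow0$ and then $\tau\downarrow0$, we find that $\e^{-d/2}(J^T_\e(G)-\E J_\e^T(G))$ converges in $W_2$ to the centered Gaussian law of variance $\int G:\mathcal Q_TG$.

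By~\eqref{approx}, the numbers $(\int G:\mathcal Q_TG)^{1/2}$ form a Cauchy family as $T\uparrow\infty$, for every $G$. So $\mathcal Q_T$ converges to a tensor $\mathcal Q$, and~\eqref{approx} gives (iv) for $J_\e(G)$. The statement for $I_\e$ follows from~(iii).\qed

\end{document}
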